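\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assertion}[thm]{}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
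\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\FP}{FP}

\begin{document}

\title[The image of the braid group]{The image of the braid group in the endomorphisms of tensor space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The braid group acts on the tensor powers of any object of a braided category, and we study the size of its image. For an arbitrary simple module of a generic quantum group, we prove that, outside a strip of fixed width along the boundary of the set of highest weights, braids span all endomorphisms which commute with the relevant diagram automorphisms, and that the Zariski closure of the braid group contains the product of the corresponding special linear groups. For an arbitrary braided fusion category, we prove that if the braid group images are finite, then the category is weakly integral. This is one of the two implications in the Property F conjecture of Naidu and Rowell.
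\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\fg$ be a simple complex Lie algebra, let $\cU_q$ be the corresponding quantum group with $q$ an indeterminate, and let $V_q$ be a non-trivial finite dimensional simple $\cU_q$-module with highest weight $\lambda$. The $R$-matrix makes the braid group $B_r$ act on $V_q^{\otimes r}$ by module endomorphisms. At a root of unity, the same construction takes place in a braided fusion category. In both settings, one would like to know how large the image of $B_r$ is.

Lehrer and Zhang \cite{LZ1} showed that this image spans $\End_{\cU_q}V_q^{\otimes r}$ when $V_q$ is strongly multiplicity free. This covers the simple modules of $\fsl_2$, the natural modules in types $A$, $B$ and $C$, and the smallest module of $G_2$. It is the starting point of their work on the three-dimensional module of $\fsl_2$, where a presentation of the endomorphism algebra was conjectured in \cite{LZ2} and established in \cite{LZ3}. Wenzl has treated spin modules \cite{W2} and, with one further generator, the minuscule modules of $E_6$ and $E_7$ \cite{W1}. The closure of the image has been determined for the Hecke, BMW and Links-Gould algebras \cite{FLW,Ku,Ma1,Ma2,MW}. All these results concern modules whose tensor square is multiplicity free. For any other module, braids fail to span already when $r=2$.

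Our first result is that this failure is a boundary phenomenon. If a simple submodule of $V_q^{\otimes r}$ has highest weight $r\lambda-\sum_ic_i\alpha_i$, call $\min_ic_i$ its \emph{depth}. Let $\Gamma$ be the group of diagram automorphisms which fix $\lambda$; it commutes with $B_r$. We prove that for every $V_q$ there is a constant $\delta$, independent of $r$, such that on the submodules of depth at least $\delta$, \emph{braids span all endomorphisms which commute with $\cU_q$ and $\Gamma$} (Theorem \ref{span}). Moreover \emph{the Zariski closure of $B_r$ contains the product of the special linear groups of the multiplicity spaces} (Theorem \ref{closure}). These submodules make up all but an exponentially small fraction of tensor space.

In a braided fusion category the image may be finite. Naidu and Rowell \cite{NR} conjectured that all the images are finite precisely when the Frobenius-Perron dimension of the category is an integer. This ``Property F conjecture'' predicts which anyons can be useful for quantum computation by braiding \cite{RW}. Finiteness is known for group-theoretical categories \cite{ERW}, and more generally for weakly group-theoretical ones \cite{GN}. The images have been shown to be infinite in particular families, notably those coming from quantum groups \cite{J,FLW,LRW,NR}, but we know of no earlier result in that direction for general categories.

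Our second result settles that direction. \emph{If $X$ is a simple object of any braided fusion category, and the square of its Frobenius-Perron dimension is not an integer, then for all large $r$ some braid acts on $X^{\otimes r}$ with infinite order} (Theorem \ref{propertyF}). No unitary, modular or pivotal structure is assumed. We do not prove the converse implication.

The first result is proved in \S\S\ref{classical} and \ref{quantum} by specialisation to $q=1$, as in \cite{LZ1,LZ2}. We apply commutative algebra to a classical form of the bialgebra of Faddeev, Reshetikhin and Takhtajan \cite{FRT}, and pass from algebras to groups by Larsen's alternative \cite{Ka}.

The second is proved in \S\S\ref{characters}--\ref{finite}, which may be read independently. The use of Galois conjugates to detect infinite images is familiar (see \cite{Mas}). The new ingredient is to weight the multiplicity spaces by Frobenius-Perron dimensions instead of quantum dimensions. When the images are finite this gives a positive definite character of $B_\infty$, and we evaluate it on Coxeter braids by means of torus links. In \S\ref{characters} we prove a general constraint on these values, which may be useful elsewhere.

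\section{The classical case}\label{classical}

\subsection{The setup}\label{setup}
It will be important to allow $\fg$ to be semisimple. Fix Chevalley generators of $\fg$, with simple roots $\alpha_i$, and the invariant form for which the short roots of each simple ideal have square length $2$. Let $V$ be a faithful finite dimensional simple $\fg$-module, with highest weight $\lambda$ and highest weight vector $v$. We regard $\fg$ as a subalgebra of $\End V$, and write $G$ for the corresponding connected subgroup of $\GL(V)$.

Let $\Gamma$ be the group of diagram automorphisms which fix $\lambda$. It acts on $V$ by $\gamma(uv)=\gamma(u)v$ for $u\in\cU(\fg)$. Put $H=\C^\times G\,\Gamma\subseteq\GL(V)$.

Let $\Omega\in\fg\otimes\fg$ be the Casimir tensor, and let $A_r\subseteq\End V^{\otimes r}$ be the algebra generated by $\Sym_r$ and the operators $\Omega_{ij}$. It commutes with $H$. It is semisimple, being closed under adjoints for an inner product invariant under a compact form of $G$.

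For a weight $\mu$ of $V^{\otimes r}$, write
\[
r\lambda-\mu=\sum_ic_i(\mu)\alpha_i,\qquad c_i(\mu)\in\Z_{\geq0}.
\]
The \emph{depth} of a simple submodule of $V^{\otimes r}$ with highest weight $\mu$ is $\min_ic_i(\mu)$. Let $D(r,\delta)$ be the sum of the simple submodules of depth at least $\delta$. It is stable under $A_r$ and $H$.

\subsection{Endomorphisms which commute with the Casimir tensor}

\begin{lem}\label{points}
Let $x\in\End V$, and suppose that $x\otimes x$ commutes with $\Omega$.
\begin{enumerate}
\item If $x$ is invertible, then $x\in H$.
\item If $x$ is not invertible, then for each $r$ the image of $x^{\otimes r}$ lies in the sum of the simple submodules of depth $0$.
\end{enumerate}
\end{lem}

\begin{proof}
The smallest subspace $S\subseteq\End V$ with $\Omega\in S\otimes S$ is $\fg$. Hence an invertible $x$ normalises $\fg$. After multiplying by an element of $G$, we may assume that $x$ induces a diagram automorphism $\gamma$. Then $x$ preserves the line $\C v$, so that $\gamma\in\Gamma$, and $x\in\C^\times\gamma$ by Schur's lemma. This proves (1).

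For (2), put $W=xV\neq V$. Then $\Omega(W\otimes W)\subseteq W\otimes W$. We may assume $W\neq0$, so that the stabiliser $\fp$ of $W$ in $\fg$ is a proper subalgebra. Let $\fn=\fp^\perp$.

If $a_1,\dots,a_m$ is a basis of a complement to $\fp$, then $\Omega\equiv\sum_ja_j\otimes a^j$ modulo $\fp\otimes\fg$, where the $a^j$ form a basis of $\fn$. The map $W\otimes W\to(V/W)\otimes V$ induced by $\Omega$ is zero, while the maps $W\to V/W$ induced by the $a_j$ are linearly independent. Therefore
\[
\fn W=0.
\]
In particular $\fn\subseteq\fp$. Since $[\fp,\fn]\subseteq\fn$, it follows that $\fn$ is a subalgebra.

We claim that each $a\in\fn$ is nilpotent. Let $a=a_s+a_n$ be its Jordan decomposition. Choose a Cartan subalgebra containing $a_s$, and let $\bar a_s$ be the complex conjugate of $a_s$ with respect to the real span of the coroots. On $V$, the element $\bar a_s$ has the same eigenspaces as $a_s$, and so is a polynomial in $a$. Thus $\bar a_s$ lies in $\fp$ and commutes with $a_n$. The form is a multiple of the Killing form on each simple ideal, so that $(a_n,\bar a_s)=0$. Hence $0=(a,\bar a_s)=(a_s,\bar a_s)$, and $a_s=0$.

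It follows that $\fn\subseteq[\fb,\fb]$ for some Borel subalgebra $\fb$, whence $\fp=\fn^\perp\supseteq\fb$. So $\fp$ is a proper parabolic subalgebra, with nilradical $\fn$. After translating $W$ by an element of $G$, we may suppose that $\fn$ contains the nilradical of the standard maximal parabolic subalgebra attached to some $\alpha_i$. The vectors of $V$ killed by that nilradical are spanned by the weight spaces with $c_i=0$. Hence $W^{\otimes r}$ lies in the sum of the weight spaces of $V^{\otimes r}$ with $c_i=0$. Such weights occur only in simple submodules whose highest weight has $c_i=0$.
\end{proof}

\subsection{The commutant of $A_r$}

\begin{thm}\label{classicalspan}
There is an integer $\delta$, depending only on $\fg$ and $V$, such that for all $r\geq2$ the restriction map $A_r\to\End_HD(r,\delta)$ is surjective.
\end{thm}

\begin{proof}
Let $R=\bigoplus_rR_r$ be the quotient of the polynomial ring $\C[\End V]$ by the ideal generated by the matrix entries of $[x\otimes x,\Omega]$. The group $G$ acts on $R$ through left multiplication on $\End V$.

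The dual of the space of forms of degree $r$ on $\End V$ is $\End_{\Sym_r}V^{\otimes r}$, evaluation at $x$ corresponding to $x^{\otimes r}$. The relations of degree $r$ are spanned by the entries of
\[
[x\otimes x,\Omega]\otimes x^{\otimes(r-2)}=[x^{\otimes r},\Omega_{12}].
\]
Their annihilator therefore consists of the operators which also commute with $\Omega_{12}$. Thus
\[
R_r^*=C_r:=\End_{A_r}V^{\otimes r},
\]
with $G$ acting by left multiplication.

The localisation $R[\det^{-1}]$ is the coordinate ring of the stabiliser of $\Omega$ in $\GL(V)$, regarded as a group scheme. Group schemes in characteristic zero are reduced, so this ring is $\C[H]$ by Lemma \ref{points}(1). Let $I$ be the kernel of $R\to R[\det^{-1}]$, and let $C_r^0$ be the span of the $h^{\otimes r}$ with $h\in H$. Then $C_r^0$ is the annihilator of $I_r$, and
\begin{equation}\label{defect}
C_r/C_r^0\cong I_r^*
\end{equation}
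as $G$-modules. We shall bound the depths of the constituents of $I_r^*$.

Let $\fa$ be the radical of the ideal $(\det)$ of $R$, and put $\bar R=R/\fa$. By the Nullstellensatz, $\bar R_r^*$ is spanned by the operators $x^{\otimes r}$ with $x$ as in Lemma \ref{points}(2). Hence all its constituents have depth $0$.

Since $R$ is Noetherian, $I$ is killed by a power of $\det$, and therefore by a power of $\fa$. The ideals $\fa^jI$ thus form a finite $G$-stable filtration of $I$, whose quotients are finitely generated graded $\bar R$-modules. Choosing generators, we obtain a finite dimensional graded $G$-module $F=\bigoplus_sF_s$ such that each constituent of $I_r^*$ occurs in some $\bar R_{r-s}^*\otimes F_s^*$.

The highest weight of such a constituent is $\mu=\mu'+\xi$, where $\mu'$ is a highest weight of $\bar R_{r-s}^*$ and $\xi$ is a weight of $F_s^*$. Now
\[
r\lambda-\mu=\bigl((r-s)\lambda-\mu'\bigr)+(s\lambda-\xi).
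\]
Some $\alpha_i$ has coefficient zero in the first term, and the second term ranges over a finite set. So there is an integer $\delta$, independent of $r$, such that all constituents of $I_r^*$ have depth less than $\delta$.

Let $z\in C_r$ be the $G$-equivariant projection onto $D(r,\delta)$. By \eqref{defect} we have $zC_r\subseteq C_r^0$. Hence the commutant $zC_rz$ of $A_r$ on $D(r,\delta)$ is spanned by $H$. As $A_r$ is semisimple, the double commutant theorem completes the proof.
\end{proof}

\begin{rem}
All coefficients of $\lambda$ with respect to the simple roots are positive. So any fixed highest weight, such as $0$, has depth at least $\delta$ once $r$ is large. Further, let $n_i<\dim V$ be the total dimension of the weight spaces of $V$ with $c_i=0$. The weight spaces of $V^{\otimes r}$ with $c_i<\delta$ have total dimension at most $n_i^r$ times a polynomial in $r$, and the simple submodules have polynomially bounded dimension. Hence $\dim D(r,\delta)/\dim V^{\otimes r}$ tends to $1$ exponentially fast.
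\end{rem}

\section{The quantum case}\label{quantum}

\subsection{Specialisation}
Keep the notation of \S\ref{setup}. Let $\cK=\C(t)$, where $q=t^e$ and $e$ is a positive integer such that the $R$-matrix is defined over $\cK$. Let $V_q$ be the $\cU_q$-module of type $1$ corresponding to $V$. The generator $\sigma_i$ of $B_r$ acts on $V_q^{\otimes r}$ as $\check R$ in the factors $i$ and $i+1$.

The group $\Gamma$ acts on $\cU_q$ by Hopf algebra automorphisms which preserve the $R$-matrix. It acts on $V_q$ by the same formula as on $V$, and its diagonal action on $V_q^{\otimes r}$ commutes with $B_r$. Define $D_q(r,\delta)\subseteq V_q^{\otimes r}$ as in the classical case.

We use the following standard facts (cf.\ \cite[\S\S 6,7]{LZ1}). Let $\cO$ be the local ring of $\C[t]$ at $t=1$.

\begin{assertion}\label{lattice}
\begin{enumerate}
\item There is an $\cO$-lattice $V_\cO\subset V_q$, stable under $\Gamma$ and the Chevalley generators, whose reduction at $t=1$ is $V$. Corresponding simple modules for $\cU_q$ and $\fg$ have the same character.
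\item The operators $\check R$ and $(\check R^2-1)/(q-1)$ preserve $V_\cO\otimes V_\cO$. They reduce to the interchange of factors and to $2\Omega$ respectively.
\item On each isotypic component of $V_q\otimes V_q$, the operator $\check R^2$ is a power of $t$.
\end{enumerate}
\end{assertion}

\begin{thm}\label{span}
Let $\delta$ be as in Theorem \ref{classicalspan}. For all $r\geq2$, the homomorphism
\[
\cK B_r\longrightarrow\End_{\cU_q\rtimes\Gamma}D_q(r,\delta)
\]
is surjective.
\end{thm}

\begin{proof}
Write $D_q=D_q(r,\delta)$ and $D=D(r,\delta)$. The lattice $\Lambda=D_q\cap V_\cO^{\otimes r}$ is a direct summand of $V_\cO^{\otimes r}$ as an $\cO$-module. Its reduction is a $\fg$-submodule with the same character as $D$. Since $D$ is a sum of isotypic components, this reduction is $D$.

If $E$ is any $\cK$-subalgebra of $\End_\cK D_q$, then $E\cap\End_\cO\Lambda$ is a direct summand of $\End_\cO\Lambda$. It therefore reduces to a subalgebra $\bar E$ of $\End D$ with $\dim_\C\bar E=\dim_\cK E$. Apply this to the image $E_1$ of $\cK B_r$, and to the algebra $E_2=\End_{\cU_q\rtimes\Gamma}D_q$ which contains it. By \ref{lattice}(2) and Theorem \ref{classicalspan},
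\[
\End_HD\subseteq\bar E_1\subseteq\bar E_2\subseteq\End_HD.
\]
Thus $E_1$ and $E_2$ have the same dimension.
\end{proof}

\begin{rem}
The condition on depth cannot be omitted, even when $\Gamma$ is trivial and $r$ is large. Take $\fg=\fsl_5$ and $V=\Lambda^2\C^5$. Up to a character, the action of $B_r$ on the highest weight vectors with $c_4=0$ is that for the $\fsl_4$-module $\Lambda^2\C^4$. The diagram automorphism of $\fsl_4$ then shows that the highest weights $r\lambda-\alpha_1-2\alpha_2$ and $r\lambda-2\alpha_2-\alpha_3$ give isomorphic non-zero representations of $B_r$, for every $r\geq3$.
\end{rem}

\subsection{The Zariski closure}
Now let $\fg$ be simple. We have a decomposition
\[
D_q(r,\delta)=\bigoplus_\pi\pi\otimes M_\pi,
\]
where the $\pi$ are pairwise non-isomorphic absolutely simple modules for $\cU_q\rtimes\Gamma$, and $B_r$ acts on the multiplicity spaces $M_\pi$. If $\Gamma$ is trivial, the $M_\pi$ are the spaces of highest weight vectors of the various weights $\mu$. In general, one decomposes these spaces further under the stabiliser of $\mu$ in $\Gamma$. Zariski closures will be taken over an algebraic closure of $\cK$.

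\begin{thm}\label{closure}
Let $\fg$ be simple, and let $V$ be any non-trivial simple module. There is an integer $\delta$ such that for all $r\geq2$, the Zariski closure of the image of $B_r$ in $\prod_\pi\GL(M_\pi)$ contains $\prod_\pi\SL(M_\pi)$. Here $\pi$ runs over the constituents of $D_q(r,\delta)$.
\end{thm}

\begin{proof}
Choose $\delta$ so that Theorem \ref{span} holds for the module $V\boxtimes V$ of $\fg\oplus\fg$. The corresponding tensor space is $V_q^{\otimes r}\otimes V_q^{\otimes r}$, with the diagonal action of $B_r$. Its part of depth at least $\delta$ is $D_q(r,\delta)\otimes D_q(r,\delta)$. The relevant group of diagram automorphisms is generated by $\Gamma\times\Gamma$ and the interchange of the two factors. So braids span the subalgebra of $\bigoplus_{\pi,\pi'}\End(M_\pi\otimes M_{\pi'})$ fixed by the interchange. Consequently all the $B_r$-modules $M_\pi\otimes M_{\pi'}$ are semisimple, and
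\begin{equation}\label{moments}
\dim\End_{B_r}(M_\pi\otimes M_{\pi'})=
\begin{cases}1&\text{if }\pi\neq\pi',\\ 2&\text{if }\pi=\pi',\ \dim M_\pi\geq2.\end{cases}
\end{equation}
Increasing $\delta$ if necessary, we may also assume by Theorem \ref{span} that the $M_\pi$ are absolutely simple. We discard those of dimension $1$.

The left side of \eqref{moments} is equal to $\dim\Hom_{B_r}(\End M_\pi,\End M_{\pi'})$, and the modules $\End M_\pi$ are semisimple because the characteristic is zero. Hence the $\fsl(M_\pi)$ are simple and pairwise non-isomorphic $B_r$-modules.

Fix $M=M_\pi$. We claim that $\sigma_1^2$ is not scalar on $M$. Otherwise $M$, twisted by a character, would be a representation of $\Sym_r$. It would then be orthogonal, and $S^2M$ would contain an invariant line. This contradicts \eqref{moments}. By \ref{lattice}(3), it follows that $\sigma_1$ has infinite order in $\PGL(M)$.

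Let $\mathfrak l$ be the Lie algebra of the closure of $B_r$ in $\prod_\pi\PGL(M_\pi)$. Its projection to $\fsl(M_\pi)$ is a non-zero $B_r$-submodule, and so is the whole of $\fsl(M_\pi)$. The kernels of these projections are distinct, as the quotients are non-isomorphic $B_r$-modules. Since the quotients are simple Lie algebras, we obtain $\mathfrak l=\bigoplus_\pi\fsl(M_\pi)$. The theorem follows on taking commutators.
\end{proof}

\begin{cor}
Fix $r$. The conclusion of Theorem \ref{closure} remains true when $t$ is specialised to any complex number outside a finite set. In particular it holds at all roots of unity of sufficiently large order.
\end{cor}

\begin{proof}
Choose bases of the $M_\pi$. The spanning statements used above amount to the non-vanishing of finitely many rational functions of $t$, and so persist outside a finite set. It remains only to exclude a finite image in some $\PGL(M)$.

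If that image is finite, apply Jordan's theorem to its inverse image in $\SL(M)$. We obtain an abelian normal subgroup whose index is bounded in terms of $\dim M$. Its span is a commutative subalgebra and a $B_r$-submodule of $\End M$, and so consists of scalars. Thus the order of $\sigma_1$ in $\PGL(M)$ is bounded. But two eigenvalues of $\sigma_1^2$ have ratio $t^a$, for a fixed $a\neq0$. This leaves finitely many values of $t$.
\end{proof}

\section{Characters of the infinite braid group}\label{characters}

We now prepare for the case of fusion categories. Let $B_\infty=\bigcup_rB_r$, and let $\phi$ be its endomorphism $\sigma_i\mapsto\sigma_{i+1}$. By a \emph{multiplicative character} of $B_\infty$ we mean a positive definite class function $\tau$ such that $\tau(1)=1$ and
\begin{equation}\label{mult}
\tau(a\,\phi^r(b))=\tau(a)\tau(b)\qquad(a\in B_r,\ b\in B_\infty).
\end{equation}

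The next result is an analogue of part of Thoma's theorem on the infinite symmetric group. Its proof adapts ideas of Okounkov \cite{O} and of Gohm and K\"ostler \cite{GK}. For characters arising from unitary $R$-matrices, the operator $L$ below was studied, and shown to be normal, by Conti and Lechner \cite{CL}.

\begin{prop}\label{thoma}
Let $\tau$ be a multiplicative character of $B_\infty$. There is a probability measure $\omega$ on the closed unit disc, whose support has no accumulation point other than $0$, such that
\[
\tau(\sigma_1\sigma_2\cdots\sigma_k)=\int z^k\,d\omega(z)\qquad(k\geq0).
\]
\end{prop}

\begin{proof}
Let $\cN$ be the von Neumann algebra generated by $B_\infty$ in the Gelfand-Naimark-Segal representation of $\tau$. Then $\tau$ extends to a faithful normal trace on $\cN$. Write $\|x\|_2=\tau(x^*x)^{1/2}$.

For either choice of sign, put $w_k=\sigma_1^{\pm1}\cdots\sigma_k^{\pm1}$, with all exponents equal. If $b\in B_r$, then $w_kbw_k^{-1}=\phi(b)$ for all $k\geq r$. Conjugation by $w_k$ preserves both the operator norm and $\|\cdot\|_2$. Hence $w_kxw_k^{-1}$ converges in $\|\cdot\|_2$ for every $x\in\cN$, and the limit extends $\phi$ to a trace preserving normal $*$-endomorphism of $\cN$.

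Let $\cN_1$ be the algebra of elements of $\cN$ which commute with $\phi(\cN)$, that is, with all $\sigma_i$ for $i\geq2$. If $x\in\cN_1$, then $w_kxw_k^{-1}=\sigma_1^{\pm1}x\sigma_1^{\mp1}$. Using both signs, we get
\begin{equation}\label{slide}
\sigma_1x=\phi(x)\sigma_1,\qquad x\sigma_1=\sigma_1\phi(x)\qquad(x\in\cN_1).
\end{equation}

Define $L\in\cN$ by requiring $\phi(L)$ to be the image of $\sigma_1$ under the trace preserving conditional expectation onto $\phi(\cN)$. Thus $\|L\|\leq1$, and
\[
\tau(Ly)=\tau(\sigma_1\phi(y))\qquad(y\in\cN).
\]
Since $\sigma_1$ commutes with $\phi^2(\cN)$, so does $\phi(L)$. Hence $L\in\cN_1$.

Let $x\in\cN_1$ and $y\in\cN$. The second relation in \eqref{slide} gives
\begin{equation}\label{destab}
\tau(x\sigma_1\phi(y))=\tau(\sigma_1\phi(xy))=\tau(Lxy).
\end{equation}
On the other hand $x$ commutes with $\phi(y)$, so the first relation gives
\[
\tau(x\sigma_1\phi(y))=\tau(\sigma_1x\phi(y))=\tau(\phi(x)\sigma_1\phi(y))=\tau(Lyx)=\tau(xLy).
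\]
Therefore $Lx=xL$. So $L$ is central in $\cN_1$, and in particular is normal. Let $\omega$ be its spectral measure with respect to $\tau$. Repeated use of \eqref{destab} yields
\[
\tau(\sigma_1\cdots\sigma_k)=\tau(L\sigma_1\cdots\sigma_{k-1})=\dots=\tau(L^k)=\int z^k\,d\omega.
\]

It remains to examine the support. We first show that
\begin{equation}\label{indep}
\tau(x\phi(y))=\tau(x)\tau(y)\qquad(x\in\cN_1,\ y\in\cN).
\end{equation}
We may take $y$ to be a braid. For $m\geq1$, the braids $\phi(y)$ and $\phi^m(y)$ are conjugate in $\phi(B_\infty)$, which commutes with $x$. So $\tau(x\phi(y))=\tau(x\phi^m(y))$. Now approximate $x$ in $\|\cdot\|_2$ by elements of $\C B_m$, and apply \eqref{mult}. This proves \eqref{indep}.

If $p\in\cN_1$ is a projection, then so is $p\phi(p)$. Hence by \eqref{destab} and \eqref{indep},
\[
|\tau(Lp)|=|\tau(p\sigma_1\phi(p))|\leq\tau(p\phi(p))=\tau(p)^2.
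\]
Let $z_0\neq0$ lie in the support of $\omega$, and take $p$ to be the spectral projection of an open disc $U$ with centre $z_0$ and radius at most $|z_0|/2$. We obtain $\frac12|z_0|\,\omega(U)\leq\omega(U)^2$, and $\omega(U)>0$. Shrinking $U$, we find that $\omega(\{z_0\})\geq|z_0|/2$. Thus only finitely many points of the support lie outside any neighbourhood of $0$.
\end{proof}

\begin{cor}\label{positivity}
Suppose that $\tau(\sigma_1\cdots\sigma_k)=\sum_{j=1}^na_jz_j^k$ for all $k\geq0$, where the $z_j$ are distinct non-zero complex numbers. Then each $a_j$ is real and non-negative.
\end{cor}

\begin{proof}
The function $u\mapsto\int(1-uz)^{-1}d\omega(z)$ is meromorphic on $\C$. Near $0$ it is equal to $\sum_ja_j(1-uz_j)^{-1}$. Comparison of residues gives $a_j=\omega(\{z_j\})$.
\end{proof}

\section{The case of fusion categories}\label{fusion}

\subsection{Basic facts}
All categories are over $\C$. Let $\cC$ be a fusion category, with fusion coefficients $N_{XY}^Z$. Sums over objects run over isomorphism classes of simple objects.

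The Frobenius-Perron dimension $\FP$ is the unique character of the Grothendieck ring which is positive on simple objects. Every character $\chi$ of that ring satisfies $|\chi(X)|\leq\FP(X)$. Put $\FP(\cC)=\sum_X\FP(X)^2$, and write $\dim\cC$ for the global dimension. If $\cC$ is spherical, the quantum dimensions $d_X$ of its simple objects are real and non-zero, and $\dim\cC=\sum_Xd_X^2$. One calls $\cC$ \emph{pseudo-unitary} if $\dim\cC=\FP(\cC)$, and \emph{weakly integral} if $\FP(\cC)\in\Z$. In the latter case $\FP(X)^2\in\Z$ for all simple $X$. For all this, see \cite[\S\S 2,8]{ENO1}.

If $\cC$ has a braiding $c$, write $\beta_{X,Y}=c_{Y,X}c_{X,Y}$. The centraliser $\cD'$ of a fusion subcategory $\cD$ consists of the objects $X$ with $\beta_{X,Y}=1$ for all $Y\in\cD$. Objects of $\cC'$ are called \emph{transparent}. We shall need the following results, which may be found in \cite{Mu1,Mu2}, \cite[\S 3]{DGNO} and \cite[Chapters 8, 9]{EGNO}.

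\begin{assertion}\label{ribbon}
Let $\cC$ be a ribbon fusion category.
\begin{enumerate}
\item The twists $\theta_X$ of the simple objects are roots of unity. For simple $X$ and $Y$, the morphism $\beta_{X,Y}$ acts as $\theta_Z/(\theta_X\theta_Y)$ on each simple summand $Z$ of $X\otimes Y$.
\item For any object $W$, the operator $(\dim\cC)^{-1}\sum_Yd_Y\tr_Y(\beta_{Y,W})$ is the projection onto the largest transparent subobject of $W$. Here $\tr_Y$ is the partial quantum trace.
\item The Drinfeld centre of $\cC$ is modular, with dimensions $(\dim\cC)^2$ and $\FP(\cC)^2$. It contains $\cC$ and its reverse $\cC^{\rm rev}$. These are each other's centralisers, and their intersection is the subcategory of transparent objects of $\cC$.
\end{enumerate}
\end{assertion}

\begin{assertion}\label{modular}
Let $\cB$ be a modular category, and put $s_{XY}=\tr\beta_{X,Y}=s_{YX}$.
\begin{enumerate}
\item The characters of the Grothendieck ring are the maps $X\mapsto s_{XJ}/d_J$, for $J$ simple. The vectors $s_J=(s_{XJ})_X$ form an orthogonal basis for the standard Hermitian inner product.
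\item For fusion subcategories $\cD$ and $\cD_1$, we have $\cD''=\cD$, and $(\cD\cap\cD_1)'$ is generated by $\cD'$ and $\cD_1'$. Moreover
\[
\dim\cD\,\dim\cD'=\dim\cB,\qquad\FP(\cD)\FP(\cD')=\FP(\cB).
\]
\end{enumerate}
\end{assertion}

\begin{definition}
A braided fusion category is \emph{bounded} if, for all objects $X$ and all $r$, every eigenvalue of every braid acting on $X^{\otimes r}$ has absolute value $1$.
\end{definition}

Some power of each braid is pure. It is therefore enough to test pure braids, acting on tensor products of simple objects. It follows that boundedness passes to $\cC^{\rm rev}$ and to Deligne products.

A tensor functor between fusion categories is faithful, and so preserves the set of eigenvalues of an endomorphism. It is called \emph{dominant} if every object of the target is a summand of an object in its image. Given a dominant braided tensor functor, the source is bounded if and only if the target is.

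\subsection{A reduction}

\begin{lem}\label{reduction}
For each braided fusion category $\cC$, there are a ribbon fusion category $\cC^\flat$, a braided fusion category $\cC_1$, and dominant braided tensor functors $\cC\to\cC_1\leftarrow\cC^\flat$, with the following properties.
\begin{enumerate}
\item $\cC$ is pseudo-unitary if and only if $\cC^\flat$ is.
\item The simple transparent objects of $\cC^\flat$ are invertible.
\item If $X\in\cC^\flat$ is simple, the largest transparent subobject of $X\otimes X^*$ is $\one$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cC_1$ be the de-equivariantisation of $\cC$ by the maximal Tannakian subcategory ${\rm Rep}(K)$ of $\cC'$ (see \cite[\S 4.2]{DGNO}). This divides both dimensions by $|K|$. The transparent objects of $\cC_1$ form the category of vector spaces or of super vector spaces. In the second case, tensoring with the odd line fixes no simple object $Y$ \cite[Proposition 2.6]{ENO2}, so that the odd line does not occur in $Y\otimes Y^*$. Thus $\cC_1$ has properties (2) and (3).

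Let $\cC^\flat$ be the sphericalisation of $\cC_1$ \cite[\S 7.21]{EGNO}. Its objects are objects $Y$ of $\cC_1$ equipped with an isomorphism $Y\to Y^{**}$ whose square is the canonical isomorphism $Y\to Y^{****}$. The braiding lifts by naturality, so $\cC^\flat$ is a ribbon category. The forgetful functor takes simple objects to simple objects, each having two preimages, and both dimensions are doubled. The three properties follow.
\end{proof}

\subsection{Involutive double braidings}

\begin{lem}\label{involutive}
A braided fusion category in which $\beta_{X,Y}^2=1$ for all $X$ and $Y$ is pseudo-unitary.
\end{lem}

\begin{proof}
The hypothesis passes along the functors of Lemma \ref{reduction}. We may therefore work in $\cC^\flat$, and it suffices to show that its simple objects are invertible.

For any objects $Y,W,Z$, consider the automorphisms
\[
a=\beta_{Y,W}\otimes1,\qquad b=1\otimes\beta_{W,Z},\qquad m=\beta_{Y,W\otimes Z}
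\]
of $Y\otimes W\otimes Z$. The involution $m$ is the product of $a$ and a conjugate of $1\otimes\beta_{Y,Z}$, both of which are involutions. So $a$ commutes with $m$. It also commutes with the full twist $mb$. Therefore $ab=ba$.

Now let $X$ and $Z$ be simple. We have
\[
\beta_{Y,X\otimes X^*}=(c_{X,Y}\otimes1)(1\otimes\beta_{Y,X^*})(c_{Y,X}\otimes1).
\]
By the previous paragraph, $\beta_{Y,X\otimes X^*}\otimes1$ commutes with $1\otimes1\otimes\beta_{X^*,Z}$ on $Y\otimes X\otimes X^*\otimes Z$. Take partial traces over $Y$, and use \ref{ribbon}(2) and Lemma \ref{reduction}(3). We find that $1\otimes\beta_{X^*,Z}$ commutes with the projection of $X\otimes X^*\otimes Z$ onto the image of ${\rm coev}_X\otimes1$. As $Z$ is simple,
\[
(1\otimes\beta_{X^*,Z})({\rm coev}_X\otimes1)=\kappa\,({\rm coev}_X\otimes1)
\]
for some scalar $\kappa$. By rigidity, $\beta_{X^*,Z}=\kappa$.

Thus the double braiding of any two simple objects is scalar. Hence $\beta_{X\otimes X^*,Z}$ is scalar. It is the identity on $\one\otimes Z$, so that $X\otimes X^*$ is transparent. By Lemma \ref{reduction}(3), $X\otimes X^*=\one$.
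\end{proof}

\subsection{The Frobenius-Perron trace}\label{fptrace}
Let $\cB$ be a modular category. By \ref{modular}(1), there is a simple object $Q$ such that
\begin{equation}\label{defQ}
s_{QY}=d_Q\FP(Y)\qquad\text{for all }Y.
\end{equation}
The following is the central step of the proof.

\begin{prop}\label{key}
Let $X$ be a simple object of a bounded fusion subcategory of $\cB$. Then
\begin{equation}\label{keyidentity}
\sum_ZN_{QX}^Z\,d_Z\theta_Z^2=d_Q\theta_Q^2\,d_X\theta_X^2.
\end{equation}
\end{prop}

\begin{proof}
Write $f=\FP(X)$, and let $\chi_Y^r$ be the character of $B_r$ on $\Hom(Y,X^{\otimes r})$. For $b\in B_r$, define
\[
\tau(b)=f^{-r}\sum_Y\FP(Y)\chi_Y^r(b).
\]
For $a\in B_r$ and $b\in B_s$, we have
\[
\chi_Z^{r+s}(a\,\phi^r(b))=\sum_{Y,Y'}N_{YY'}^Z\,\chi_Y^r(a)\chi_{Y'}^s(b).
\]
Since $\FP$ is a ring homomorphism, it follows that $\tau$ is a well defined class function on $B_\infty$, that $\tau(1)=1$, and that \eqref{mult} holds.

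Consider a composition factor of the $B_r$-module $\Hom(Y,X^{\otimes r})$. The traces of braids on it are bounded, by hypothesis. Braids span its endomorphism algebra by Burnside's theorem, and the trace form is non-degenerate. So the image of $B_r$ is a bounded group, and the composition factor is unitarisable. Thus each $\chi_Y^r$ is positive definite, and $\tau$ is a multiplicative character.

We now evaluate $\tau$ by the graphical calculus of ribbon categories \cite[Chapter I]{T}. A loop labelled $Q$ which encircles a simple object $Y$, with linking number $1$, acts on $Y$ as $s_{QY}/d_Y$. By \eqref{defQ}, the number
\[
d_Qf^r\tau(b)=\sum_Ys_{QY}\chi_Y^r(b)
\]
is therefore the invariant of the link formed by the closure of $b$, labelled $X$, and its axis, labelled $Q$.

Take $b=\sigma_1\cdots\sigma_k\in B_{k+1}$. Its closure is an unknot with framing $k$. Together with the axis it forms the positive torus link of type $(2,2k+2)$, which is the closure of $\sigma_1^{2k+2}\in B_2$. (Both are the link of two smooth plane branches with intersection multiplicity $k+1$, such as $x=0$ and $x=y^{k+1}$.) Hence
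\begin{equation}\label{torus}
d_Qf^{k+1}\tau(\sigma_1\cdots\sigma_k)=\theta_X^k\,\tr\bigl(\beta_{Q,X}^{k+1}\bigr).
\end{equation}

For each root of unity $\zeta$, put
\[
w_\zeta=d_Q^{-1}\sum_{Z:\ \theta_Z=\zeta\theta_Q\theta_X}N_{QX}^Z\,d_Z.
\]
These numbers are real, and $\tr(\beta_{Q,X}^n)=d_Q\sum_\zeta w_\zeta\zeta^n$ for all $n$, by \ref{ribbon}(1). So \eqref{torus} becomes
\[
\tau(\sigma_1\cdots\sigma_k)=\sum_\zeta\frac{\zeta w_\zeta}{f}\left(\frac{\theta_X\zeta}{f}\right)^k.
\]
By Corollary \ref{positivity}, $\zeta w_\zeta\geq0$ for all $\zeta$. As $w_\zeta$ is real, it vanishes unless $\zeta=\pm1$. Therefore
\[
\tr(\beta_{Q,X}^2)=\tr(\beta_{Q,X}^0)=d_Qd_X,
\]
which is \eqref{keyidentity}.
\end{proof}

\subsection{Bounded categories}

\begin{thm}\label{pseudo}
Every bounded braided fusion category is pseudo-unitary.
\end{thm}

\begin{proof}
By Lemma \ref{reduction}, we may assume that the category $\cC$ is ribbon, and that the simple objects of its transparent subcategory $\cE$ are invertible. Let $\cB$ be the Drinfeld centre of $\cC$. By \ref{ribbon}(3), it suffices to show that $\cB$ is pseudo-unitary. Centralisers are now taken in $\cB$.

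By \ref{ribbon}(3) and \ref{modular}(2), the subcategory $\cB_0=\cE'$ is generated by $\cC$ and $\cC^{\rm rev}$. There is thus a dominant braided functor $\cC\boxtimes\cC^{\rm rev}\to\cB_0$, and $\cB_0$ is bounded.

Double braiding with the invertible objects of $\cE$ defines a grading $\cB=\bigoplus_g\cB_g$ by a finite abelian group, with trivial component $\cB_0$. Let $Q$ be as in \eqref{defQ}, and let $\cB_g$ be the component containing it. Frobenius reciprocity gives
\[
Q\cdot\sum_{X\in\cB_0}d_XX=d_Q\sum_{Z\in\cB_g}d_ZZ
\]
in the complexified Grothendieck ring. Taking dimensions, we obtain
\begin{equation}\label{equalnorm}
\sum_{X\in\cB_0}d_X^2=\sum_{Z\in\cB_g}d_Z^2.
\end{equation}

Consider the space of complex functions on the set of simple objects of $\cB$, with its standard norm. For each simple $Y$, define an operator on this space by $(N_Yu)(X)=\sum_ZN_{YX}^Zu(Z)$. By \ref{modular}(1), the $s_J$ form an orthogonal basis of eigenvectors, with
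\[
N_Ys_J=\frac{s_{YJ}}{d_J}\,s_J.
\]
In particular the operator $T=d_Q^{-1}N_Q$ has eigenvalue $\FP(J)/d_J$ on $s_J$. All these eigenvalues have absolute value at least $1$.

Let $\cP$ consist of the direct sums of simple objects $J$ with $|d_J|=\FP(J)$. If $J$ and $J'$ are two such simple objects, then
\[
\FP(J)\FP(J')=\Bigl|\sum_ZN_{JJ'}^Zd_Z\Bigr|\leq\sum_ZN_{JJ'}^Z|d_Z|\leq\sum_ZN_{JJ'}^Z\FP(Z).
\]
The outer terms are equal, so every summand of $J\otimes J'$ lies in $\cP$. Hence $\cP$ is a fusion subcategory, and it is evidently pseudo-unitary.

For $h=0$ and $h=g$, let $u_h$ be the function equal to $d_Z\theta_Z^2$ on the simple objects $Z$ of $\cB_h$, and zero elsewhere. The function $Tu_g$ is supported on $\cB_0$. Proposition \ref{key}, applied to every simple object of $\cB_0$, therefore says that
\[
Tu_g=\theta_Q^2\,u_0.
\]
By \eqref{equalnorm}, we have $\|Tu_g\|=\|u_0\|=\|u_g\|$. So $u_g$ lies in the span of the eigenvectors of $T$ whose eigenvalue has absolute value $1$, and the same is then true of $u_0$. That is, $u_0$ is a linear combination of the $s_J$ with $J\in\cP$.

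Let $Y$ be a simple object of $\cP'$. Then $s_{YJ}=d_Yd_J$ for all $J\in\cP$, whence $N_Yu_0=d_Yu_0$. Evaluating at $\one$ gives $u_0(Y)=d_Y$. Therefore $Y\in\cB_0$ and $\theta_Y^2=1$.

By \ref{ribbon}(1), all double braidings in $\cP'$ have square $1$. So $\cP'$ is pseudo-unitary, by Lemma \ref{involutive}. Finally, \ref{modular}(2) gives
\[
\dim\cB=\dim\cP\,\dim\cP'=\FP(\cP)\FP(\cP')=\FP(\cB).\qedhere
\]
\end{proof}

\section{Finite images and weak integrality}\label{finite}

\subsection{The conjecture of Naidu and Rowell}

\begin{thm}\label{propertyF}
Let $X$ be an object of a braided fusion category over $\C$.
\begin{enumerate}
\item Suppose that for all $r$, every eigenvalue of every braid on $X^{\otimes r}$ is a root of unity. Then the fusion subcategory generated by $X$ is weakly integral.
\item If $X$ is simple and $\FP(X)^2\notin\Z$, then for all sufficiently large $r$, some element of $B_r$ has an eigenvalue on $X^{\otimes r}$ which is not a root of unity.
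\end{enumerate}
In particular, a braided fusion category whose braid group representations all have finite image is weakly integral.
\end{thm}

\begin{proof}
Let $\cC$ be the fusion subcategory generated by $X$. Each of its simple objects is a summand of a tensor power of $X$. The action of a pure braid on a product of such objects is thus a summand of the action of a cabled braid on a tensor power of $X$. So under the hypothesis of (1), all eigenvalues of braids on tensor powers of all objects of $\cC$ are roots of unity.

Let $\iota$ be any automorphism of the field $\C$, and let $\cC^\iota$ be obtained from $\cC$ by extension of scalars along $\iota$. It has the same fusion rules as $\cC$, and its global dimension is $\iota(\dim\cC)$. Since $\iota$ permutes the roots of unity, $\cC^\iota$ is bounded. By Theorem \ref{pseudo},
\[
\iota(\dim\cC)=\FP(\cC^\iota)=\FP(\cC).
\]
Hence the algebraic integer $\FP(\cC)=\dim\cC$ is fixed by every $\iota$, and so lies in $\Z$. This proves (1).

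Statement (2) follows, because an eigenvalue of $b$ on $X^{\otimes r}$ is also an eigenvalue of $b$ on $X^{\otimes(r+1)}$. For the last statement, take $X$ to be the sum of all the simple objects.
\end{proof}

Green and Nikshych \cite{GN} proved that weakly group-theoretical braided fusion categories have finite braid group images. In view of Theorem \ref{propertyF}, the whole conjecture would now follow from a positive answer to the question in \cite{ENO2} of whether every weakly integral fusion category is weakly group-theoretical.

\subsection{Some open problems}
The following questions remain.
\begin{enumerate}
\item The constant $\delta$ of Theorem \ref{span} comes from a Noetherian argument. Give an explicit bound for it, and list the modules for which one may take $\delta=0$.
\item Bound the number of strings needed in Theorem \ref{propertyF}(2), for example in terms of the rank of the category.
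\item Is every pseudo-unitary braided fusion category bounded? This is the converse of Theorem \ref{pseudo}.
\item Find an analogue of Theorem \ref{closure} for an arbitrary unitary braided fusion category which is not weakly integral. For mapping class groups of higher genus in the $SO(3)$ theory, see \cite{DGS}.
\end{enumerate}

\end{document}
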